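\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}^2}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Soliton Resolution for Waves Coupled to Several Moving Charges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Maxwell field in $\R^3$ coupled to $N$ extended charges whose trajectories are determined by the field (the Abraham model). The data are arbitrary of finite energy, and the charge profile satisfies the Wiener condition. We prove that all accelerations tend to zero and that the field splits, in the energy norm, into $N$ traveling solitons and a free wave. This holds as $t\to\infty$ for generic charges, and in the time average for all charges. For a radially decreasing profile we obtain the complete resolution, with limiting velocities, for any number of charges of one sign and for any two charges. In particular, a bound classical atom collapses. The main new tool is a rigidity theorem: point charges which do not radiate move on an algebraic curve.
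\end{abstract}

\maketitle

\section{Introduction}

We write the electromagnetic field on $\R^3$ as one complex vector $F=E+iB$. Without charges it solves
\begin{equation}\label{eq:free}
\partial_tF=-i\curl F,\qquad \dv F=0 .
\end{equation}
Each component of $F$ is then a free wave, and the solution operator $U(t)=e^{-it\curl}$ is unitary on $L^2$.

Next, fix a real radial charge profile $\varphi\in C_c^\infty(\R^3)$, supported in the unit ball, with $\int\varphi=1$. A unit charge with this profile and constant velocity $v$, $|v|<1$, carries the traveling wave $S_v(x-vt)$, where $S_v=E_v+iB_v$ and
\begin{equation}\label{eq:soliton}
\begin{gathered}
E_v=-\nabla\phi_v+(v\cdot\nabla\phi_v)v,\qquad B_v=v\times E_v,\qquad \phi_v=\varphi*\Gamma_v,\\
\Gamma_v(x)=\tfrac1{4\pi}\big((1-|v|^2)|x|^2+(v\cdot x)^2\big)^{-1/2}.
\end{gathered}
\end{equation}
We call $S_v$ a soliton.

\smallskip

Waves in the presence of localized objects with \emph{prescribed} motion are by now well understood. Chen \cite{Ch1} proved Strichartz estimates, energy bounds and scattering for
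\[
\partial_{tt}u-\Delta u+V(x-Y(t))u=0
\]
when the time-like trajectory $Y$ approaches a straight line. See \cite{Ch2,CJ} for several potentials and \cite{Ch3} for multi-solitons attached to such potentials. These estimates are aimed at the dynamics of traveling solitons. There the trajectories are unknowns, the solitons attract or repel each other, and one would like to prove that the motion straightens out, instead of assuming it.

For large data this is the soliton resolution conjecture. For energy critical wave equations in $\R^3$ it was proved for radial solutions, where nothing travels, in \cite{DKM,JLX}, and without symmetry along a sequence of times in \cite{DJKM}. A version with fixed profiles was recently shown to fail \cite{CHS}.

\smallskip

In this paper we treat the large data problem for the oldest model of interacting solitons, that of Abraham \cite{Abr}. There are $N$ particles with masses $m_j>0$, charges $e_j\neq0$, positions $q_j$, velocities $v_j=\dot q_j$ and momenta $p_j=m_j\gamma(v_j)v_j$, where $\gamma(v)=(1-|v|^2)^{-1/2}$. The equations are
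\begin{gather}
\partial_tF=-i\curl F-\sum_jJ_j,\qquad \dv F=\sum_je_j\varphi(x-q_j),\label{eq:maxwell}\\
\dot p_j=f_j[F]:=e_j\int\varphi(x-q_j)\,(E+v_j\times B)\,dx,\label{eq:lorentz}
\end{gather}
with $J_j=e_jv_j\varphi(x-q_j)$. The energy
\[
\mathcal E=\sum_jm_j\gamma(v_j)+\tfrac12\|F\|_{L^2}^2
\]
is conserved, and all data of finite energy give a unique global solution, see \cite{KS,BDD}. We always assume the \emph{Wiener condition}
\begin{equation}\label{eq:wiener}
\hat\varphi(k)\neq0\quad\text{for all }k\in\R^3,
\end{equation}
which was introduced in \cite{KSK}. It excludes the classical radiationless oscillations of a single extended charge \cite{Goe}.

\smallskip

For $N=1$, Komech--Spohn \cite{KS} proved that the acceleration tends to zero and that the field approaches a soliton locally. Imaikin--Komech--Mauser \cite{IKM} showed that the velocity converges, and Imaikin--Komech--Spohn \cite{IKS} obtained a decomposition in the energy norm for weak coupling. For $N\ge2$, Kunze--Spohn \cite{KuS} described slow and widely separated charges on long but finite time intervals. We refer to Spohn's book \cite{Sp} for the background. We are not aware of an earlier result on the limit $t\to\infty$ of general solutions with $N\geq2$.

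The obstacle is interference. For one particle, the radiation determines the acceleration. For several particles, the emitted waves can cancel, and there are accelerated motions which emit nothing at all (Remark \ref{rem:hyperbola}). Moreover, the Coulomb force is of long range, and the particles may form clusters on many scales.

\subsection{Main results}

We consider three conditions. The first two concern the model and the third concerns the solution.
\begin{itemize}
\item[(G)] No two disjoint sets of particles have the same nonzero total charge.
\item[(M)] The profile $\varphi$ is a nonincreasing function of $|x|$, and either $N=2$ or all $e_j$ have the same sign.
\item[(B)] For each pair $j,k$, as $t\to\infty$ the distance $|q_j(t)-q_k(t)|$ either stays bounded or tends to infinity.
\end{itemize}
Condition (G) holds for all charges outside finitely many hyperplanes. Condition (M) is compatible with \eqref{eq:wiener}. Indeed, if $\chi$ is a radially nonincreasing bump of integral one supported in $|x|\le\frac12$ and $\chi_\lambda=\lambda^3\chi(\lambda\,\cdot)$, one can take $\varphi=\int_1^2\chi_\lambda*\chi_\lambda\,d\lambda$.

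\begin{thm}[Soliton resolution]\label{thm:resolution}
For every finite energy solution of \eqref{eq:maxwell}--\eqref{eq:lorentz} there is a divergence free $F_+\in L^2$ such that
\[
\epsilon(t):=\Big\|F(t)-\sum_je_jS_{v_j(t)}(\cdot-q_j(t))-U(t)F_+\Big\|_{L^2}+\sum_j|\dot v_j(t)|
\]
satisfies
\begin{equation}\label{eq:mean}
\lim_{T\to\infty}\frac1T\int_0^T\epsilon(t)\,dt=0 .
\end{equation}
If any one of {\rm(G), (M), (B)} holds, then
\begin{equation}\label{eq:alltimes}
\lim_{t\to\infty}\epsilon(t)=0 .
\end{equation}
\end{thm}

Under (M) the description is complete.

\begin{thm}[Asymptotic completeness]\label{thm:complete}
Assume {\rm(M)}. Every finite energy solution has the following properties as $t\to\infty$.
\begin{enumerate}
\item For each pair $j,k$, the distance $|q_j(t)-q_k(t)|$ tends to $0$ or to $\infty$.
\item Each velocity $v_j(t)$ has a limit $v_j^+$, with $|v_j^+|<1$.
\item $\big\|F(t)-\sum_je_jS_{v_j^+}(\cdot-q_j(t))-U(t)F_+\big\|_{L^2}\to0$.
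\end{enumerate}
Without {\rm(M)}, every solution which satisfies {\rm(1)} also satisfies {\rm(2)} and {\rm(3)}.
\end{thm}

\begin{cor}[Collapse of the classical atom]\label{cor:atom}
Let $N=2$ and let $\varphi$ be radially nonincreasing. If
\[
\mathcal E<m_1+m_2+\tfrac12(e_1^2+e_2^2)\|S_0\|_{L^2}^2,
\]
then $|q_1(t)-q_2(t)|\to0$, and the two particles have a common limiting velocity.
\end{cor}

The right-hand side is the energy of two solitons at rest at infinite distance. So the hypothesis says that the pair is bound, which is possible when $e_1e_2<0$.

\begin{rem}
No smallness, symmetry, separation or decay beyond finite energy is assumed. Two questions are left open. For $N\geq3$ charges of both signs which violate (G), we prove only \eqref{eq:mean} in general. Also, for $N\ge3$ charges of both signs there can be equilibria of distinct particles, such as charges $4,-1,4$ equally spaced on a line. We do not know whether the velocities converge in the presence of such molecules.
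\end{rem}

The proofs rest on a statement about point charges which does not involve the equations of motion.

\begin{defn}[Admissible trajectories]
A curve $q:\R\to\R^3$ is admissible if $\dot q$ is Lipschitz and $\sup|\dot q|<1$. Its world line is $\{(t,q(t))\}\subset\R^4$.
\end{defn}

\begin{defn}[Non-radiating families]\label{def:nonrad}
Let $q_1,\dots,q_n$ be smooth admissible trajectories with charges $e_j\ne0$. For $s\in\R$ and $\omega\in\Sp$ define $\tau_j(s,\omega)$ by $\tau_j-\omega\cdot q_j(\tau_j)=s$, and let $\Pi_\omega$ be the orthogonal projection onto $\omega^\perp$. The family is non-radiating if, for every $\omega$,
\begin{equation}\label{eq:nonrad}
s\longmapsto\sum_je_j\,\Pi_\omega q_j(\tau_j(s,\omega))\quad\text{is affine.}
\end{equation}
A point of $\R^4$ is \emph{charged} if the charges of the world lines through it have a nonzero sum. A time is \emph{regular} if the set of pairs $(j,k)$ with $q_j=q_k$ is constant near it.
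\end{defn}

Up to a constant, the second derivative of \eqref{eq:nonrad} is the radiation field in the direction $\omega$. The regular times form an open dense set.

\begin{thm}[Rigidity]\label{thm:rigidity}
Consider a non-radiating family.
\begin{enumerate}
\item The charged points lie in a semialgebraic subset of $\R^4$ of dimension at most one.
\item Suppose that {\rm(G)} holds, or that all $q_j-q_k$ are bounded for $t\geq0$. Then $\ddot q_j(t)=0$ whenever $t$ is regular and $(t,q_j(t))$ is charged.
\item If all charges have the same sign, then for large $t>0$ each $q_j$ is a convergent Laurent series $w_jt+b_j+c_jt^{-1}+\cdots$.
\end{enumerate}
\end{thm}

\begin{rem}\label{rem:hyperbola}
Put equal charges on the two branches of the hyperbola $x_1^2=v^2t^2+b^2$, $x_2=x_3=0$, where $0<v<1$ and $b>0$. On the hyperplane $t-\omega\cdot x=s$, the two values of $x_1$ solve a quadratic equation, and their sum is $2v^2\omega_1s/(1-v^2\omega_1^2)$. This accelerated pair is therefore non-radiating, and (2) needs some hypothesis.
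\end{rem}

This example is an instance of Abel's theorem, and Theorem \ref{thm:rigidity} is a converse of Abel's theorem in which only the real null hyperplanes are available. The use of Burgers' equation to generate higher moments is classical in that subject, see Griffiths \cite{Gri} and Henkin--Passare \cite{HP}. The argument which removes fractional powers is modeled on Rellich's \cite{Rel}. Vieta's formulas along algebraic world lines appear, for another purpose, in \cite{KKM}.

From the one-particle theory we take the subtraction of the comoving soliton \cite{IKS} and the energy--momentum functional \cite{IKM}. We repeatedly use that a time-like curve crosses a light cone only once, which is the principle behind the reversed Strichartz estimates of \cite{Ch1}.

\subsection*{Notation}
We write $\langle x\rangle=(1+|x|^2)^{1/2}$, $\|F\|=\|F\|_{L^2}$ and $\langle F,G\rangle=\operatorname{Re}\int F\cdot\overline G$. Implicit constants in $\lesssim$ and $\simeq$ may depend on $\varphi$, the masses, the charges and the energy.

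\subsection*{Organization}
Section \ref{sec:prelim} collects facts about solitons, retarded fields and free waves. Theorem \ref{thm:rigidity} is proved in Section \ref{sec:rigid}. In Section \ref{sec:limit} we show that the trajectories are non-radiating in the limit, and deduce that the accelerations decay. Section \ref{sec:scatter} contains the proof of Theorem \ref{thm:resolution}, and Section \ref{sec:complete} that of Theorem \ref{thm:complete} and Corollary \ref{cor:atom}. The appendix records an expansion of the far field.

\section{Preliminaries}\label{sec:prelim}

Fix a solution of finite energy. Conservation of energy gives $|v_j|\le\bar v<1$ and $\|F(t)\|\lesssim1$. Differentiating \eqref{eq:lorentz} repeatedly and moving the spatial derivatives onto $\varphi$, we see that every derivative of $v_j$ is bounded. All trajectories below have speed at most $\bar v$ and uniformly bounded acceleration.

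\subsection{Solitons}
The map $v\mapsto S_v$ is smooth with values in $L^2$, and $\dv S_v=\varphi$. From \eqref{eq:soliton},
\begin{equation}\label{eq:comoving}
E_v+v\times B_v=-(1-|v|^2)\nabla\phi_v,\qquad B_v-v\times E_v=0 .
\end{equation}
The force of a unit soliton of velocity $v'$ on a unit charge of velocity $v$ at relative position $x$ is
\[
\mathbf f(v,v',x)=\varphi*(E_{v'}+v\times B_{v'})(x).
\]
It is smooth, and odd in $x$.

\begin{lem}\label{lem:monotone}
If $\varphi$ is radially nonincreasing, then $x\cdot\mathbf f(v,v,x)>0$ for $x\neq0$.
\end{lem}

\begin{proof}
The function $h=\varphi*\varphi$ is radially nonincreasing, and by \eqref{eq:comoving} we have $\mathbf f(v,v,\cdot)=-(1-|v|^2)\nabla(h*\Gamma_v)$. Take $v$ along a coordinate axis. Then $\Gamma_v$ is even in each $x_i$ and strictly decreasing in $|x_i|$. Let $y^*$ be the reflection of $y$ in $\{y_i=0\}$. For $x_i>0$,
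\[
\partial_i(h*\Gamma_v)(x)=\int_{y_i>0}\partial_ih(y)\,\big[\Gamma_v(x-y)-\Gamma_v(x-y^*)\big]\,dy<0 .
\]
Since $h*\Gamma_v$ is even in $x_i$, the claim follows.
\end{proof}

\subsection{Retarded fields}
Let $q$ be admissible. The retarded time $\tau$ of $(t,x)$ is defined by $t-\tau=|x-q(\tau)|=:r$. One has $r\simeq|x-q(t)|$. Along any other admissible trajectory, $\tau$ is a bi-Lipschitz function of $t$. With $n=(x-q(\tau))/r$ and $v=\dot q(\tau)$, the Li\'enard--Wiechert field is $F^{\rm pt}[q]=E+i\,n\times E$, where
\begin{equation}\label{eq:LW}
4\pi E=\frac{(1-|v|^2)(n-v)}{(1-n\cdot v)^3\,r^2}+\frac{n\times\big((n-v)\times\ddot q(\tau)\big)}{(1-n\cdot v)^3\,r}.
\end{equation}
The field $F[q]:=\varphi*F^{\rm pt}[q]$ solves Maxwell's equations with charge density $\varphi(x-q(t))$ and the corresponding current, and
\begin{equation}\label{eq:pointwise}
|F[q](t,x)|\lesssim\langle x-q(t)\rangle^{-1}.
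\end{equation}
For $q(t)=vt$ it equals $S_v(x-vt)$, and the electric part of $F^{\rm pt}[q]$ is a positive multiple of $x-vt$, homogeneous of degree $-2$.

Set
\[
S_j(t)=e_jS_{v_j(t)}(\cdot-q_j(t)),\qquad G_j(t)=e_j(\dot v_j\cdot\partial_v)S_{v_j(t)}(\cdot-q_j(t)).
\]
Then $G_j$ is divergence free, $\|G_j\|\lesssim|\dot v_j|$, and
\begin{equation}\label{eq:Sj}
\partial_tS_j=-i\curl S_j-J_j+G_j .
\end{equation}
Hence $Z:=F-\sum_jS_j$ is divergence free and bounded in $L^2$, and $Y(t):=U(-t)Z(t)$ satisfies
\begin{equation}\label{eq:Y}
\dot Y(t)=-\sum_jU(-t)G_j(t).
\end{equation}
Let $q_j^T$ equal $q_j$ for $t\geq T$, and its tangent line at $T$ for $t\le T$. Put $F_j^T=e_jF[q_j^T]$. By uniqueness, for $t\geq T$,
\begin{gather}
F_j^T(t)=S_j(t)+Z_j^T(t),\qquad Z_j^T(t):=-\int_T^tU(t-s)G_j(s)\,ds,\label{eq:duhamel}\\
F(t)=U(t)Y(T)+\sum_jF_j^T(t).\label{eq:split}
\end{gather}

We need Huygens' principle in the form
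\begin{equation}\label{eq:huygens}
U(t-s)G_j(s)=0\quad\text{on }\{|x-q_j(s)|<t-s-1\}.
\end{equation}
To see it, note that for $t\ge0$ the field $S_0+U(t)(S_v-S_0)$ is the retarded field of a charge which has velocity $v$ for negative times and then rests at the origin. By the formula for the retarded potentials it equals $S_0$ for $|x|<t-1$. Now differentiate in $v$.

\subsection{Free waves}
A \emph{test wave} is a solution $\psi(t)=U(t)\psi_0$ of \eqref{eq:free} with $\hat\psi_0\in C_c^\infty(\R^3\setminus\{0\})$. Such data are dense among divergence free fields in $L^2$. By \eqref{eq:wiener}, the map $\psi\mapsto\varphi*\psi$ is a bijection of the test waves.

\begin{lem}\label{lem:test}
{\rm(1)} If $\psi$ is a test wave, $q$ is admissible and $L\geq0$, then
\[
\int_{|t|\geq L}|\psi(t,q(t))|\,dt\lesssim_\psi(1+L+|q(0)|)^{-1}.
\]
{\rm(2)} If $\psi_0\in L^2$ is divergence free and $\mathcal K\subset L^2$ is compact, then
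\[
\sup_{h\in\mathcal K,\ y\in\R^3}|\langle h(\cdot-y),U(t)\psi_0\rangle|\to0\quad\text{as }|t|\to\infty .
\]
\end{lem}

\begin{proof}
By stationary phase, $|\psi(t,x)|\lesssim\langle|t|+|x|\rangle^{-1}\langle|t|-|x|\rangle^{-2}$. We have $|t|+|q(t)|\gtrsim|t|+|q(0)|$. On each half line, $|t|-|q(t)|$ is monotone with slope at least $1-\bar v$ in modulus. This gives (1). Part (2) follows from the same pointwise bound when $h\in L^1$ and $U(t)\psi_0$ is a test wave, and then in general by density.
\end{proof}

For a test wave $\psi$,
\begin{equation}\label{eq:pairing}
\frac d{dt}\langle F,\psi\rangle=-\sum_j\langle J_j,\psi\rangle ,
\end{equation}
and the right-hand side is integrable by Lemma \ref{lem:test}(1). Also $\langle S_j,\psi\rangle\to0$ by Lemma \ref{lem:test}(2). As $Y$ is bounded in $L^2$, there is a divergence free $F_+\in L^2$ with
\begin{equation}\label{eq:weak}
Y(t)\rightharpoonup F_+,\qquad \langle F(t),\psi(t)\rangle\to\langle F_+,\psi(0)\rangle\qquad(t\to\infty).
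\end{equation}
The first term of $\epsilon(t)$ equals $\|Y(t)-F_+\|$.

\section{Non-radiating Point Charges}\label{sec:rigid}

For $\lambda\in\C$ define two complex linear forms in $z=(t,x)\in\C^4$:
\[
\zeta_\lambda(z)=x_1+ix_2-\lambda(t+x_3),\qquad s_\lambda(z)=t-x_3-\lambda(x_1-ix_2)-\bar\lambda\,\zeta_\lambda(z).
\]
Then $s_\lambda=(1+|\lambda|^2)(t-\omega\cdot x)$, where
\[
\omega=\omega(\lambda)=\frac{(2\operatorname{Re}\lambda,\,2\operatorname{Im}\lambda,\,1-|\lambda|^2)}{1+|\lambda|^2}\in\Sp .
\]
The real linear map $\pi_\lambda=(s_\lambda,\zeta_\lambda):\R^4\to\R\times\C$ has kernel $\R(1,\omega)$. In particular $\zeta_\lambda$ is a linear combination of $s_\lambda$ and the components of $\Pi_\omega x$. Note that
\begin{equation}\label{eq:dbar}
\partial_{\bar\lambda}s_\lambda=-\zeta_\lambda,\qquad\partial_{\bar\lambda}\zeta_\lambda=0 .
\end{equation}

\begin{lem}\label{lem:det}
Let $v\in\R^3$, $|v|<1$, and $\delta\in\C^3$. Put $V=(1,v)$ and $\Delta=(0,\delta)$. If
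\[
s_\lambda(V)\zeta_\lambda(\Delta)-s_\lambda(\Delta)\zeta_\lambda(V)=0
\]
for three values of $\lambda$, then $\delta=0$.
\end{lem}

\begin{proof}
With $\eta=\delta+i\,v\times\delta$, the left-hand side equals
\[
(\eta_1+i\eta_2)-2\lambda\eta_3-\lambda^2(\eta_1-i\eta_2).
\]
So $\eta=0$, which gives $|\delta|\le|v||\delta|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
\emph{Step 1: the moments are polynomials.}
Let $z_j(s,\lambda)$ be the point of the $j$-th world line with $s_\lambda(z_j)=s$, and let $\zeta_j(s,\lambda)=\zeta_\lambda(z_j)$. These functions are smooth. Both $\partial_sz_j$ and $\partial_{\bar\lambda}z_j$ are multiples of the tangent vector of the world line. Differentiating $s_\lambda(z_j)=s$ and using \eqref{eq:dbar}, we get $\partial_{\bar\lambda}z_j=\zeta_j\partial_sz_j$. Hence $\zeta_j$ solves Burgers' equation
\[
\partial_{\bar\lambda}\zeta_j=\zeta_j\,\partial_s\zeta_j .
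\]
The moments $M_k=\sum_je_j\zeta_j^k$ therefore satisfy
\[
\partial_{\bar\lambda}M_k=\frac k{k+1}\,\partial_sM_{k+1},\qquad k\geq1 .
\]
The moment $M_0$ is constant, and $\partial_s^2M_1=0$ by \eqref{eq:nonrad}. By induction $\partial_s^{k+1}M_k=0$. So for each $\lambda$, every $M_k$ is a polynomial in $s$.

\smallskip
\emph{Step 2: a plane algebraic curve.}
Fix $\lambda$. The $M_k(s)$ are the moments of the signed measure $\mu_s=\sum_je_j\delta_{\zeta_j(s)}$ on $\C$. Let $\nu$ be the largest number of atoms of $\mu_s$ for $s\in\R$. If $\nu=0$ the conclusions of this step are empty, so let $\nu\geq1$. Define the polynomials
\[
H(s)=\det(M_{a+b}(s))_{0\le a,b<\nu},\qquad
P(s,\xi)=\det\begin{pmatrix}(M_{a+b}(s))_{0\le a<\nu,\ 0\le b\le\nu}\\ 1\quad\xi\quad\cdots\quad\xi^\nu\end{pmatrix}.
\]
If $\mu_s$ has fewer than $\nu$ atoms, then $H(s)=0$. If $\mu_s=\sum_{i=1}^\nu Q_i\delta_{\xi_i}$ with distinct $\xi_i$ and $Q_i\ne0$, then Vandermonde's formula gives
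\[
H(s)=\prod_iQ_i\prod_{i<i'}(\xi_i-\xi_{i'})^2\neq0,\qquad P(s,\xi)=H(s)\prod_i(\xi-\xi_i).
\]
So $H\not\equiv0$. For all but finitely many real $s$, the support of $\mu_s$ is exactly the set of roots of $P(s,\cdot)$, and these roots are simple.

For large $s>0$ label the roots as analytic algebraic functions $\xi_1(s),\dots,\xi_\nu(s)$. They are $O(s)$, because each is one of the $\zeta_j$. The weights solve the Vandermonde system
\begin{equation}\label{eq:vand}
\sum_iQ_i\,\xi_i(s)^k=M_k(s),\qquad k\geq0,
\end{equation}
so they are continuous in $s$. Each is a sum of some of the $e_j$, so they are constant. The identities \eqref{eq:vand} persist under analytic continuation in $s$. This has two consequences.

First, if continuation along a loop carries $\xi_i$ to $\xi_{i'}$, then $Q_i=Q_{i'}$.

Second, no continuation of $\xi_i$ has a pole at a finite point. Indeed, solving the equations with indices $k,\dots,k+\nu-1$ gives $Q_i\xi_i^k=\sum_{b<\nu}c_{ib}(s)M_{k+b}(s)$, with algebraic functions $c_{ib}$ independent of $k$. So the order of a pole of $\xi_i^k$ is bounded independently of $k$. It follows that the symmetric polynomials of the $\xi_i$ are polynomials in $s$.

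We claim that under either hypothesis of (2),
\begin{equation}\label{eq:affine}
\text{every }\xi_i\text{ is an affine function of }s .
\end{equation}
Under (G), the $Q_i$ are distinct, since they are the nonzero total charges of disjoint sets. Then each $\xi_i$ is single valued and has no poles. It is a polynomial of growth $O(s)$, as claimed.

If instead the $q_j-q_k$ are bounded for $t\geq0$, then the $\xi_i-\xi_{i'}$ are bounded as $s\to+\infty$. The coefficients of $\prod_{i\neq i'}(\xi-\xi_i+\xi_{i'})$ are polynomials in $s$ which are bounded as $s\to+\infty$, so they are constant. Thus the differences $\xi_i-\xi_{i'}$ are constant. Since $\sum_i\xi_i$ is a polynomial of growth $O(s)$, we again get \eqref{eq:affine}.

\smallskip
\emph{Step 3: proof of {\rm(1)}.}
Call $\lambda$ \emph{good} if $\pi_\lambda$ is injective on the union of the world lines. If $\lambda$ is not good, then $\omega(\lambda)$ is the direction of a light ray joining two distinct points on two world lines. Such directions lie on countably many smooth curves in $\Sp$, parametrized by the time of the later point. So almost every $\lambda$ is good.

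For good $\lambda$, every charged point belongs to
\[
\mathcal S_\lambda=\pi_\lambda^{-1}\{(s,\xi):\xi\in\supp\mu_s\}.
\]
By Step 2 this set is semialgebraic of dimension at most two. It is invariant under translation by $\R(1,\omega(\lambda))$. Take three distinct good values of $\lambda$, and suppose that the intersection of the three sets has dimension two. Then it contains a piece of smooth surface which is open in each of them. This surface is tangent to three distinct null directions. That is impossible, because three distinct null directions are linearly independent. This proves (1).

\smallskip
\emph{Step 4: proof of {\rm(2)}.}
Let $t$ be regular and $(t,q_j(t))$ charged. The nearby points of this world line are charged too. For good $\lambda$, \eqref{eq:affine} shows that the graph of the smooth function $\zeta_j(\cdot,\lambda)$ lies locally in a finite union of lines. Hence $\partial_s^2\zeta_j=0$ there. Since $\partial_s\zeta_j=\zeta_\lambda(1,\dot q_j)/s_\lambda(1,\dot q_j)$, this is the equation of Lemma \ref{lem:det} with $v=\dot q_j(t)$ and $\delta=\ddot q_j(t)$. So $\ddot q_j(t)=0$.

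\smallskip
\emph{Step 5: proof of {\rm(3)}.}
Now all points of the world lines are charged. For large $|t|$, the set in (1) is a finite disjoint union of graphs of semialgebraic functions of $t$, and these have convergent Puiseux expansions at infinity, see \cite{BCR}. So each $q_k$ has a real Puiseux expansion at $+\infty$ and one at $-\infty$. In particular, for large $t>0$,
\[
q_j(t)=w_jt+\sum_{\alpha<1}c_\alpha t^\alpha,\qquad |w_j|<1,\quad c_\alpha\in\R^3 .
\]
Continue this series along a large half circle. The result is
\[
\tilde q(t)=w_jt+\sum_{\alpha<1}c_\alpha e^{i\pi\alpha}|t|^\alpha,\qquad t\ll-1,
\]
which is holomorphic in a sector around the negative axis. It suffices to show that $\tilde q$ is real, for then $c_\alpha=0$ unless $\alpha$ is an integer.

Fix $\lambda$ and put $\tilde z(t)=(t,\tilde q(t))$ and $V=(1,w_j)$. By analytic continuation, $P(s_\lambda(\tilde z),\zeta_\lambda(\tilde z))=0$. Since $s_\lambda(V)>0$, for $s\ll-1$ there is a complex $\tilde t\sim s/s_\lambda(V)$ with $s_\lambda(\tilde z(\tilde t))=s$. Then $\zeta_\lambda(\tilde z(\tilde t))$ is a root of $P(s,\cdot)$, so by Step 2 it equals $\zeta_k(s,\lambda)$ for some $k$. Choose $k$ which occurs along a sequence $s\to-\infty$. By the pigeonhole principle the same $k$ works for three values of $\lambda$.

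Suppose that $\tilde q\neq q_k$ near $-\infty$. Then $\tilde q(t)-q_k(t)=|t|^\beta(\delta+o(1))$ for some $\beta$ and some $\delta\in\C^3\setminus\{0\}$. Write $z_k(s,\lambda)=(t,q_k(t))$. Along the sequence, both $s_\lambda$ and $\zeta_\lambda$ vanish on
\[
\tilde z(\tilde t)-(t,q_k(t))=(\tilde t-t)(V+o(1))+|t|^\beta\big((0,\delta)+o(1)\big).
\]
So the determinant of the two forms on $V+o(1)$ and $(0,\delta)+o(1)$ is zero. In the limit, Lemma \ref{lem:det} gives $\delta=0$, a contradiction. Hence $\tilde q=q_k$ is real.
\end{proof}

\section{Limiting Trajectories}\label{sec:limit}

We return to the fixed solution. Let $t_n\to\infty$, fix an index $i$, and put $x_n=q_i(t_n)$. After passing to a subsequence there is a set of indices $\mathcal C\ni i$ such that
\[
q_j(t_n+\cdot)-x_n\to\bar q_j\ \text{ in }C^\infty_{\rm loc}(\R)\quad(j\in\mathcal C),\qquad |q_j(t_n)-x_n|\to\infty\quad(j\notin\mathcal C).
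\]
We call $(\bar q_j)_{j\in\mathcal C}$ a \emph{limiting family}, and write $\bar v_j$, $\bar p_j$ for its velocities and momenta.

\begin{prop}\label{prop:limit}
Every limiting family is non-radiating and satisfies
\begin{equation}\label{eq:limitEOM}
\dot{\bar p}_j=e_j\int\varphi(x-\bar q_j)(\bar E+\bar v_j\times\bar B)\,dx,\qquad \bar E+i\bar B=\sum_{k\in\mathcal C}e_kF[\bar q_k].
\end{equation}
\end{prop}

\begin{proof}
Insert \eqref{eq:split} with $T=0$ into \eqref{eq:lorentz}. The force due to the free wave tends to zero by Lemma \ref{lem:test}(2), and that due to $k\notin\mathcal C$ tends to zero by \eqref{eq:pointwise}. For $k\in\mathcal C$, the field near $(t_n,x_n)$ depends only on $q_k$ on a bounded interval around $t_n$, so it converges. This gives \eqref{eq:limitEOM}.

Let $\psi$ be a test wave and $\psi_n(t,x)=\psi(t-t_n,x-x_n)$. By \eqref{eq:pairing} and \eqref{eq:weak},
\[
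\sum_j\int_0^\infty\langle J_j,\psi_n\rangle\,dt=\langle F(0)-F_+,\psi_n(0)\rangle .
\]
The right-hand side tends to zero by Lemma \ref{lem:test}(2). By Lemma \ref{lem:test}(1), the terms with $j\notin\mathcal C$ tend to zero, and we may pass to the limit in the others. We apply this to $\psi$ and $i\psi$, and recall that $\varphi*\psi$ is an arbitrary test wave. Thus
\begin{equation}\label{eq:annihilate}
\sum_{j\in\mathcal C}e_j\int_\R\bar v_j(t)\cdot\psi(t,\bar q_j(t))\,dt=0\qquad\text{for every test wave }\psi .
\end{equation}

Let $\mathbf m(\omega)\in\C^3$ be smooth with $i\omega\times\mathbf m=\mathbf m$, and let $\hat b\in C_c^\infty(\R\setminus\{0\})$. Then
\[
\psi(t,x)=\int_{\Sp}b(t-\omega\cdot x)\,\mathbf m(\omega)\,d\omega
\]
is a test wave. For this choice, \eqref{eq:annihilate} reads
\[
\int_{\Sp}\int_\R b(s)\,\mathbf m(\omega)\cdot\Xi(s,\omega)\,ds\,d\omega=0,\qquad \Xi=\partial_s\sum_{j\in\mathcal C}e_j\bar q_j(\tau_j(s,\omega)).
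\]
The function $\Xi$ is real, bounded and continuous. We may multiply $\mathbf m$ by any smooth function of $\omega$, so the inner integral vanishes for each $\omega$. Hence the Fourier transform of $\mathbf m\cdot\Xi(\cdot,\omega)$ is supported at the origin, and $\mathbf m\cdot\Xi$ is independent of $s$. Where $\mathbf m\ne0$, its real and imaginary parts span $\omega^\perp$. This proves \eqref{eq:nonrad}.
\end{proof}

\begin{prop}\label{prop:classify}
Let $(\bar q_j)_{j\in\mathcal C}$ be a limiting family.
\begin{enumerate}
\item In all cases, $\ddot{\bar q}_j(t)\to0$ as $t\to+\infty$.
\item If {\rm(G)} holds, or if all $\bar q_j-\bar q_k$ are bounded for $t\ge0$, then every $\bar q_j$ is affine.
\item If {\rm(M)} holds, then all $\bar q_j$ are equal to one affine function.
\end{enumerate}
\end{prop}

\begin{proof}
Let $t$ be regular and suppose that $(t,\bar q_j(t))$ is not charged. The particles at this point move together near $t$, and their charges sum to zero. Summing \eqref{eq:limitEOM} over them shows that $\gamma(\bar v_j)\bar v_j$ is locally constant. So $\ddot{\bar q}_j(t)=0$. Together with Theorem \ref{thm:rigidity}(2) and the density of regular times, this proves (2).

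For (1), it remains to consider large regular times at which $(t,\bar q_j(t))$ is charged. Near such a time, by Theorem \ref{thm:rigidity}(1), $\bar q_j$ agrees with one of finitely many Puiseux series in $t$. A series which occurs at arbitrarily large times has exponents at most one, because $|\bar v_j|<1$. Its second derivative therefore tends to zero. This proves (1).

Now assume (M). Either all charges have one sign and Theorem \ref{thm:rigidity}(3) applies, or there are two opposite charges and (G) holds. In both cases, as $t\to+\infty$,
\[
\bar q_j=w_jt+b_j+O(t^{-1}),\qquad\bar v_j=w_j+O(t^{-2}),\qquad\dot{\bar v}_j=O(t^{-3}).
\]
Divide $\mathcal C$ into classes according to the value of $w_j$. Let $f_{jk}$ be the contribution of the particle $k$ to the right-hand side of \eqref{eq:limitEOM}.

If $w_j=w_k$, the two particles stay at bounded distance. Apply \eqref{eq:duhamel} to $\bar q_k$ with $T=t-C$ for a large constant $C$. This gives
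\begin{equation}\label{eq:near}
f_{jk}=e_je_k\,\mathbf f(\bar v_j,\bar v_k,\bar q_j-\bar q_k)+O(t^{-3}).
\end{equation}
If $w_j\neq w_k$, the retarded time is comparable to $t$. By \eqref{eq:LW}, the field of $k$ near $\bar q_j$ is that of a point charge moving on $x=w_kt$, up to $O(t^{-3})$. So $f_{jk}=O(t^{-2})$, and for some $c_{jk}>0$,
\begin{equation}\label{eq:far}
w_j\cdot f_{jk}=c_{jk}\,e_je_k\,w_j\cdot(w_j-w_k)\,t^{-2}+O(t^{-3}).
\end{equation}

Let $A$ be a class with velocity $w$. Letting $t\to\infty$ in \eqref{eq:limitEOM} gives $\sum_{k\in A}e_je_k\mathbf f(w,w,b_j-b_k)=0$ for $j\in A$. Multiply by $b_j$ and sum over $j$. Since $\mathbf f$ is odd,
\[
\sum_{j<k\text{ in }A}e_je_k\,(b_j-b_k)\cdot\mathbf f(w,w,b_j-b_k)=0 .
\]
Under (M), all products $e_je_k$ with $j\neq k$ have the same sign. By Lemma \ref{lem:monotone}, the $b_j$ with $j\in A$ are equal. Thus $\bar q_j-\bar q_k=O(t^{-1})$ in $A$, and we may replace both velocities in \eqref{eq:near} by $w$ at the cost of $O(t^{-3})$. Using oddness again, $\sum_{j,k\in A}f_{jk}=O(t^{-3})$.

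Choose $A$ with $|w|$ maximal. Sum \eqref{eq:limitEOM} over $j\in A$ and multiply by $w$. By \eqref{eq:far},
\[
\sum_{j\in A,\ k\in\mathcal C\setminus A}c_{jk}\,e_je_k\,w\cdot(w-w_k)=0 .
\]
Here $w\cdot(w-w_k)\geq\frac12|w-w_k|^2>0$, so all the terms are nonzero and have the same sign. Hence $A=\mathcal C$. By (2) the trajectories are affine, and they all equal $wt+b$ for a single $b$.
\end{proof}

Put $a(t)=\sum_j|\dot v_j(t)|$.

\begin{cor}\label{cor:accel}
In all cases $T^{-1}\int_0^Ta(t)\,dt\to0$. If {\rm(G)}, {\rm(M)} or {\rm(B)} holds, then $a(t)\to0$. If {\rm(M)} holds, then each $|q_j-q_k|$ tends to $0$ or to $\infty$.
\end{cor}

\begin{proof}
Under (B), the differences $\bar q_j-\bar q_k$ in a limiting family are bounded. So under any of the three conditions, all limiting families are affine, and $a(t)\to0$ by compactness. Under (M), Proposition \ref{prop:classify}(3) shows that $|q_j-q_k|$ has no limit point in $(0,\infty)$. By continuity it tends to $0$ or to $\infty$.

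In general, let $\mathcal X$ be the set of locally uniform limits of $|\dot v_i|(t_n+\cdot)$ with $t_n\to\infty$. It is compact and invariant under translations. By Proposition \ref{prop:classify}(1), each $h\in\mathcal X$ tends to zero at $+\infty$. Suppose that the averages of $|\dot v_i|$ over $[0,T]$ do not tend to zero. Then a weak limit of the measures $T^{-1}\int_0^T\delta_{|\dot v_i|(t+\cdot)}\,dt$ is an invariant probability measure $\mu$ on $\mathcal X$ with $\int h(0)\,d\mu>0$. But $\int h(0)\,d\mu=\int h(t)\,d\mu\to0$ as $t\to\infty$, by dominated convergence. This is a contradiction.
\end{proof}

\section{Scattering}\label{sec:scatter}

We now improve the weak convergence \eqref{eq:weak} to convergence in norm. No decay rate is known for the accelerations, and we do not know that the radiation of a single particle has bounded energy. Instead we pair the radiation emitted before time $t$ with that emitted after time $t$. By Huygens' principle, only the waves in flight between two particles contribute. Define
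\[
a^*(t)=\sup_{L\geq1}\frac1L\int_{\max(0,t-L)}^ta(s)\,ds .
\]

\begin{prop}\label{prop:inflight}
As $t\to\infty$, one has $\|Y(t)-F_+\|^2\lesssim a^*(t)^{1/3}+o(1)$.
\end{prop}

\begin{proof}
By \eqref{eq:Y} and \eqref{eq:duhamel}, $Y(t)=Y(0)+\sum_kU(-t)Z_k^0(t)$. Hence
\[
\|Y(t)-F_+\|^2=\langle Y(t)-F_+,Y(0)-F_+\rangle+\sum_k\langle Y(t)-F_+,U(-t)Z_k^0(t)\rangle .
\]
The first term is $o(1)$ by \eqref{eq:weak}. Fix $t$ and $k$, and put $\psi(s)=U(s-t)Z_k^0(t)$ for $s\geq t$. By \eqref{eq:Y} and \eqref{eq:weak}, the $k$-th term equals
\[
\lim_{t'\to\infty}\sum_j\int_t^{t'}\langle G_j(s),\psi(s)\rangle\,ds .
\]
From \eqref{eq:Sj} we have $\frac d{ds}\langle S_j,\psi\rangle=\langle G_j-J_j,\psi\rangle$. Let $\tilde S_j$ and $\tilde J_j$ be the soliton and the current of the tangent line of $q_j$ at time $t$. Then $\frac d{ds}\langle\tilde S_j,\psi\rangle=-\langle\tilde J_j,\psi\rangle$ and $\tilde S_j(t)=S_j(t)$. Subtracting, and using Lemma \ref{lem:test}(2) for the boundary terms at $t'$, we obtain
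\[
\int_t^{t'}\langle G_j,\psi\rangle\,ds=\int_t^{t'}\langle J_j-\tilde J_j,\psi\rangle\,ds+o(1)\qquad(t'\to\infty).
\]
So it suffices to bound
\[
I=\int_t^\infty\int_{|x-q(s)|\le1}|\psi(s,x)|\,dx\,ds
\]
for any admissible $q$ with $q(t)=q_j(t)$. Let $d=|q_j(t)-q_k(t)|$. We give two estimates.

First, $\psi(s)=-\int_0^tU(s-s')G_k(s')\,ds'$. We have $|q(s)-q_k(s')|\le d+\bar v(s-s')$ for $s'\le t\le s$. By \eqref{eq:huygens}, only pairs with $s-s'\lesssim d+1$ contribute to $I$. Since $\|G_k(s')\|\lesssim a(s')$,
\begin{equation}\label{eq:I1}
I\lesssim(d+1)^2a^*(t).
\end{equation}

Second, let $d\geq10$. Let $\hat q$ agree with $q_k$ on $[0,t]$ and with its tangent lines at $0$ and $t$ outside this interval. Let $\check q$ be the tangent line of $q_k$ at $t$. By \eqref{eq:duhamel},
\[
\psi=e_k\,\varphi*\big(F^{\rm pt}[\hat q]-F^{\rm pt}[\check q]\big)\qquad\text{for }s\geq t .
\]
Consider a point $x=q(s)+y$ with $|y|\le2$. The difference of the point fields vanishes at $(s,x)$ if $|x-q_k(t)|<s-t$. Otherwise both retarded times $\tau$ are at most $t$. The corresponding distances $r=s-\tau$ then satisfy $|r-d|\le\bar vr+2$, so $r\simeq d$. In particular $s-t\lesssim d$ and $t-\tau\lesssim d$. By \eqref{eq:LW}, the difference is bounded by
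\[
Cd^{-2}+Cd^{-1}a(\tau)\mathbf 1_{[0,t]}(\tau),
\]
where $\tau$ is the retarded time for $\hat q$. For fixed $y$ the map $s\mapsto\tau$ is bi-Lipschitz. Integration in $s$ and $y$ gives
\begin{equation}\label{eq:I2}
I\lesssim d^{-1}+a^*(t).
\end{equation}
As $a^*$ is bounded, \eqref{eq:I1} and \eqref{eq:I2} together give $I\lesssim a^*(t)^{1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:resolution}]
Recall that $\epsilon(t)=\|Y(t)-F_+\|+a(t)$. Under (G), (M) or (B), Corollary \ref{cor:accel} gives $a(t)\to0$, and hence $a^*(t)\to0$. Proposition \ref{prop:inflight} now yields \eqref{eq:alltimes}.

In general, the Hardy--Littlewood maximal inequality and Corollary \ref{cor:accel} give, for every $\kappa>0$,
\[
|\{t\in[0,T]:a^*(t)>\kappa\}|\lesssim\kappa^{-1}\int_0^Ta(t)\,dt=o(T).
\]
Since $a^*$ is bounded, the averages of $(a^*)^{1/6}$ tend to zero, and \eqref{eq:mean} follows.
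\end{proof}

\section{Asymptotic Completeness}\label{sec:complete}

To prove that the velocities converge, we must control the momentum exchanged by particles which move apart. The bound \eqref{eq:pointwise} just fails to be integrable in time. The next lemma gains a power of the distance on average. The reason is that finitely many charges cannot emit a narrow beam: a strong signal in one direction costs energy in all nearby directions.

\begin{lem}\label{lem:exchange}
There is $\alpha=\alpha(N)>0$ with the following property. Let $q_k$, $k\in A$, be at most $N$ admissible trajectories. Suppose that $F_A=\sum_{k\in A}e_kF[q_k]$ satisfies $\|F_A(t)\|\le K$ for $t\le t^*$. Let $q$ be admissible and put $d(t)=\min_{k\in A}|q(t)-q_k(t)|$. Then for all large $D$ and every interval $I\subset(-\infty,t^*]$ of length at most $KD$,
\[
\int_{I\cap\{d\geq D\}}\sup_{|y|\le1}|F_A(t,q(t)+y)|\,dt\lesssim_KD^{-\alpha}.
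\]
\end{lem}

\begin{proof}
Put $\alpha=100^{-N^2}$ and $\ell_i=D^{100^i\alpha}$ for $0\le i\le N^2$. Thus $\ell_{i+1}=\ell_i^{100}\le D$.

\emph{Step 1: loud times are rare.}
Fix $i<N^2$, write $\ell=\ell_i$, and fix $k\in A'\subset A$. We say that $A'$ is \emph{isolated} at time $\tau$ if
\[
|q_{k'}(\tau)-q_k(\tau)|\le2\ell\quad(k'\in A'),\qquad|q_{k'}(\tau)-q_k(\tau)|\geq\tfrac12(1-\bar v)\ell^{100}\quad(k'\in A\setminus A').
\]
At such a time, Lemma \ref{lem:far} gives a function $\Phi_\tau$ on $[-1,1]\times\Sp$, with Lipschitz constant $O(\ell)$, such that
\begin{equation}\label{eq:farA}
F_{A'}(\tau+r+\sigma,\,q_k(\tau)+r\omega)=r^{-1}\Phi_\tau(\sigma,\omega)+O(\ell^2r^{-2})\qquad(r\geq\ell^3).
\end{equation}
Call $\tau$ \emph{loud} for $(i,k,A')$ if $A'$ is isolated at $\tau$ and $\sup|\Phi_\tau|\geq\ell^{-1}$.

Let $I'$ be an interval of length $\ell^{20}$ such that $t_1:=\sup I'+\ell^{20}\le t^*$, and let $\tau\in I'$ be loud. Then $|\Phi_\tau|\geq(2\ell)^{-1}$ on a set of $(\sigma,\omega)$ of measure $\gtrsim\ell^{-6}$. Consider the corresponding points at time $t_1$, for which $r=t_1-\tau-\sigma\simeq\ell^{20}$. By \eqref{eq:pointwise}, the particles of $A\setminus A'$ contribute $O(\ell^{-100})$ there. So \eqref{eq:farA} gives $|F_A|\gtrsim(\ell r)^{-1}$ at these points, and
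\[
\int_{\left||x-q_k(\tau)|-(t_1-\tau)\right|\le1}|F_A(t_1,x)|^2\,dx\gtrsim\ell^{-8}.
\]
These shells are disjoint for values of $\tau$ which are more than $2/(1-\bar v)$ apart. Since $\|F_A(t_1)\|\le K$, the loud times in $I'$ have measure $O(\ell^8)$. This is a fraction $O(\ell^{-12})$ of $I'$.

\emph{Step 2: the field at the remaining times.}
Let $t\in I$ with $d(t)\geq D$. For $k\in A$, let $z_k=(\tau_k,q_k(\tau_k))$ be the retarded point of $(t,q(t))$ on the $k$-th world line. Then $t-\tau_k\gtrsim D$. Call $t$ \emph{exceptional} if some $\tau_k$ is loud for some $(i,k,A')$.

The map $t\mapsto\tau_k$ is bi-Lipschitz, so the relevant $\tau_k$ lie in an interval of length $O(D)$ which ends before $t^*-cD$. Cut this interval into pieces of length $\ell_i^{20}\le D^{1/5}$ and apply Step 1. It follows that the exceptional times have measure $O(D^{1-12\alpha})$. By \eqref{eq:pointwise}, they contribute $O(D^{-12\alpha})$ to the integral.

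Suppose that $t$ is not exceptional. There are fewer than $N^2$ pairs, so for some $i<N^2$ none of the distances $|z_k-z_{k'}|$ lies in $(\ell_i,\ell_{i+1}]$. The relation $|z_k-z_{k'}|\le\ell_i$ then divides $A$ into classes. Let $A'$ be a class and $k\in A'$. The points $z_{k'}$ lie on one backward light cone, so $|\tau_k-\tau_{k'}|\le|q_k(\tau_k)-q_{k'}(\tau_{k'})|$. Hence
\[
\tfrac12(1-\bar v)|z_k-z_{k'}|\le|q_{k'}(\tau_k)-q_k(\tau_k)|\le2|z_k-z_{k'}|,
\]
and $A'$ is isolated at $\tau_k$. As $\tau_k$ is not loud, \eqref{eq:farA} gives
\[
|F_{A'}(t,q(t)+y)|\lesssim(\ell_iD)^{-1}+\ell_i^2D^{-2}\lesssim D^{-1-\alpha}\qquad(|y|\le1).
\]
Summing over the classes and integrating over $I$ completes the proof.
\end{proof}

For $|w|\le\bar v$ we use the symmetric bilinear form
\[
\mathcal Q_w(F,F')=\int E'\cdot(E+w\times B)+B'\cdot(B-w\times E)\,dx .
\]
One has $\frac12\mathcal Q_w(F,F)=\frac12\|F\|^2-w\cdot\int E\times B\simeq\|F\|^2$. By \eqref{eq:comoving},
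\begin{equation}\label{eq:orth}
\mathcal Q_w(S_w(\cdot-y),F')=0\qquad\text{if }\dv F'=0 .
\end{equation}
If $F'$ solves Maxwell's equations with the sources of the particles $j\in A$, then the balance of energy and momentum reads
\begin{equation}\label{eq:balance}
\frac d{dt}\,\tfrac12\mathcal Q_w(F',F')=-\sum_{j\in A}(v_j-w)\cdot f_j[F'].
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:complete}]
Under (M), property (1) is part of Corollary \ref{cor:accel}. From now on we assume only (1). Then (B) holds, so by Theorem \ref{thm:resolution},
\begin{equation}\label{eq:strong}
\|Y(t)-F_+\|\to0 .
\end{equation}
Thus (3) follows from (2). Call the classes of the relation $|q_j-q_k|\to0$ \emph{lumps}. Within a lump $v_j-v_k\to0$, because the accelerations are bounded. Distances between different lumps tend to infinity.

\emph{Step 1: groups.}
Choose $T_n\to\infty$ such that $v_j(T_n)\to w_j$ for every $j$. Divide the particles into \emph{groups} according to the value of $w_j$. Each group is a union of lumps. Fix $\delta\in(0,1)$ smaller than one tenth of the distance between any two distinct $w_j$. Below, $T=T_n$, and $o(1)$ refers to $n\to\infty$, uniformly in $t\geq T$.

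For a group $A$ with velocity $w$, put
\[
F_A=\sum_{j\in A}F_j^T,\qquad S_A=\sum_{j\in A}e_jS_w(\cdot-q_j),\qquad\mathcal N_A=\sum_{j\in A}|v_j-w|^2+\|F_A-S_A\|^2 .
\]
Then $\mathcal N_A(T)=o(1)$. Suppose that $\mathcal N_A\le\delta^2$ on $[T,t^*]$ for every group. We will show that $\mathcal N_A=o(1)$ on this interval, uniformly in $t^*$. By continuity, the bound then holds on $[T,\infty)$ for large $n$. Letting $n\to\infty$ gives $v_j(t)\to w_j$, which is (2).

\emph{Step 2: coercivity.}
Define
\[
\mathcal H_A=\sum_{j\in A}m_j\gamma(v_j)(1-w\cdot v_j)+\tfrac12\mathcal Q_w(F_A,F_A).
\]
We have $\gamma(v)(1-w\cdot v)-\gamma(w)^{-1}\simeq|v-w|^2$. The field $F_A-S_A$ is divergence free, so by \eqref{eq:orth},
\[
\mathcal Q_w(F_A,F_A)=\mathcal Q_w(S_A,S_A)+\mathcal Q_w(F_A-S_A,F_A-S_A).
\]
By (1), $\mathcal Q_w(S_A,S_A)$ converges as $t\to\infty$. Its limit is $\mathcal Q_w(S_w,S_w)$ times the sum of the squared charges of the lumps in $A$. Therefore
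\begin{equation}\label{eq:coercive}
\mathcal N_A(t)\lesssim\mathcal N_A(T)+|\mathcal H_A(t)-\mathcal H_A(T)|+o(1).
\end{equation}

\emph{Step 3: almost conservation.}
By \eqref{eq:lorentz}, \eqref{eq:balance} and \eqref{eq:split},
\begin{equation}\label{eq:dH}
\frac d{dt}\mathcal H_A=\sum_{j\in A}(v_j-w)\cdot\Big(f_j[U(t)Y(T)]+\sum_{A'\neq A}f_j[F_{A'}]\Big).
\end{equation}

We begin with the free wave. Given $\kappa>0$, choose a test wave $\psi$ with $\|\psi(0)-F_+\|\le\kappa$. By Lemma \ref{lem:test}(1), $\int_T^\infty|f_j[\psi]|\,dt=o(1)$. By \eqref{eq:strong}, the free wave $\psi'=U(t)Y(T)-\psi$ has norm at most $2\kappa$ for large $n$. Applying \eqref{eq:balance} to $F_A+\psi'$, $F_A$ and $\psi'$, we get
\[
\sum_{j\in A}(v_j-w)\cdot f_j[\psi']=-\frac d{dt}\mathcal Q_w(F_A,\psi').
\]
Since $\|F_A\|\lesssim1$ on $[T,t^*]$, the integral of this term is $O(\kappa)$. As $\kappa$ is arbitrary, the free wave contributes $o(1)$ to the integral of \eqref{eq:dH}.

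Next let $j\in A$, and let $A'\neq A$ be a group with velocity $w'$. We have $\|F_{A'}(t)\|\lesssim1$ for all $t\le t^*$: on $[T,t^*]$ by assumption, and before $T$ because $F_{A'}$ is then a sum of solitons. Let $d(t)=\min_{k\in A'}|q_j(t)-q_k(t)|$. By (1), $d_n:=\inf_{t\geq T_n}d(t)\to\infty$. For $k\in A'$ and $t\in[T,t^*]$,
\[
(v_j-v_k)\cdot\frac{w-w'}{|w-w'|}\geq8\delta .
\]
So the set $\{t\in[T,t^*]:d(t)\le2D\}$ is covered by at most $N$ subintervals of $[T,t^*]$ of length $O(D/\delta)$. We apply Lemma \ref{lem:exchange} on these intervals and sum over dyadic $D\geq d_n/2$. This gives
\[
\int_T^{t^*}|f_j[F_{A'}]|\,dt\lesssim_\delta d_n^{-\alpha}=o(1).
\]
Hence $\mathcal H_A(t)-\mathcal H_A(T)=o(1)$ on $[T,t^*]$, and \eqref{eq:coercive} gives $\mathcal N_A=o(1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:atom}]
Condition (M) holds. The longitudinal part of $F$ is $\sum_je_jS_0(\cdot-q_j)$, so
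\[
\mathcal E\geq m_1+m_2+\tfrac12\|e_1S_0(\cdot-q_1)+e_2S_0(\cdot-q_2)\|^2 .
\]
If $|q_1-q_2|\to\infty$, the right-hand side tends to $m_1+m_2+\frac12(e_1^2+e_2^2)\|S_0\|^2$, contrary to the hypothesis. By Theorem \ref{thm:complete}, $|q_1-q_2|\to0$ and both velocities converge. Their limits must then agree.
\end{proof}

\appendix

\section{The far field}

\begin{lem}\label{lem:far}
Let $q$ be admissible, let $\ell$ be large, and suppose that $|q(t_0)-x_0|\le2\ell$. There is a bounded function $\Phi$ on $[-1,1]\times\Sp$, with Lipschitz constant $O(\ell)$, such that
\[
F[q](t_0+r+\sigma,\,x_0+r\omega)=r^{-1}\Phi(\sigma,\omega)+O(\ell^2r^{-2})\qquad\text{for }r\geq\ell^3 .
\]
The constants depend only on $\varphi$ and on the bounds for the speed and the acceleration of $q$.
\end{lem}

\begin{proof}
By \eqref{eq:LW},
\[
F^{\rm pt}[q](t,x)=\int\delta(t-\tau-\rho)\Big(\frac{\mathcal A(n,\dot q(\tau))\,\ddot q(\tau)}{\rho}+O(\rho^{-2})\Big)\,d\tau ,
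\]
where $\rho=|x-q(\tau)|$, $n=(x-q(\tau))/\rho$, and $\mathcal A$ is a smooth matrix. Take $(t,x)=(t_0+r+\sigma,x_0+r\omega)$ and convolve with $\varphi$. Only the times $\tau$ with $|t-\tau-\rho|\le1$ contribute. They form an interval of bounded length, on which $|\tau-t_0|+|q(\tau)-x_0|\lesssim\ell$. On this interval,
\[
\rho=r-\omega\cdot(q(\tau)-x_0)+O(\ell^2/r),\qquad n=\omega+O(\ell/r).
\]
Let $\varphi_1(y_1)=\iint\varphi(y)\,dy_2dy_3$. The integral of $\varphi$ over the sphere with center $x-q(\tau)$ and radius $t-\tau$ equals $\varphi_1(\rho-t+\tau)+O(1/r)$. Since $\varphi_1$ is smooth and compactly supported, the expansion holds with
\[
\Phi(\sigma,\omega)=\int\varphi_1\big(\tau-t_0-\sigma-\omega\cdot(q(\tau)-x_0)\big)\,\mathcal A(\omega,\dot q(\tau))\,\ddot q(\tau)\,d\tau .
\]
The bounds on $\Phi$ follow by differentiating under the integral sign.
\end{proof}

\end{document}
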